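\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\AAA}{\mathbb A}
\newcommand{\GG}{\mathbb G}
\newcommand{\CO}{\mathcal O}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CP}{\mathcal P}
\newcommand{\CV}{\mathcal V}
\newcommand{\CX}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\prim}{\mathrm{prim}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
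\DeclareMathOperator{\Ext}{Ext}

\title{An effective irreducibility theorem for Hurwitz spaces over arbitrary curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Christ, He, and Tyomkin proved that the Hurwitz spaces of simple coverings of the projective line are irreducible in every characteristic. We extend their theorem to every target curve $Y$, with an explicit bound that involves only the degree and the genus $h$ of $Y$. The space of primitive simple coverings of $Y$ of degree $d$ and genus $g$ is irreducible if $g\ge 100d^5h$, in every degree and characteristic. If the characteristic exceeds $d/2$, then $g\ge 40dh$ suffices. We also prove a linear statement valid in all characteristics: the primitive coverings of given degree and arithmetic genus with at least $20dh$ nodes all lie in one irreducible component.
\end{abstract}

\maketitle
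\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the irreducibility of Hurwitz spaces of coverings of an arbitrary curve in arbitrary characteristic. Let $Y$ be a smooth projective connected curve of genus $h$ over an algebraically closed field $k$ of characteristic $p\ge 0$. Following \cite{CHT25}, we call a separable degree-$d$ covering $X\to Y$ by a smooth curve \emph{simple} if all its fibers have at least $d-1$ points, and the different has multiplicity $1$ at every ramification point (multiplicity $2$ if $p=2$). A covering is \emph{primitive} if $X$ is connected and the map does not factor through a connected \'etale covering of $Y$ of degree greater than one. We write $H^\prim_{g,d}(Y)$ for the space of primitive simple coverings of degree $d$ and genus $g$. For $Y=\PP^1$, this is the classical Hurwitz space.

Over the complex numbers, the problem is topological. The case $Y=\PP^1$ is the theorem of L\"uroth, Clebsch, and Hurwitz. After work of Berstein and Edmonds \cite{BE84}, Gabai and Kazez \cite{GK87} classified the simple coverings of all closed surfaces. Their theorem shows that $H^\prim_{g,d}(Y)$ is irreducible whenever it is non-empty; see \cite[Theorem~1.3]{Buj14}. For coverings with enough branch points, see also \cite{GHS02,Kan05}.

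Fulton's specialization argument \cite{Ful69} carries these results over to characteristic $p>d$. It breaks down for $p\le d$, where coverings can have inseparable reduction and even their existence is delicate; see \cite{Oss08}. For $Y=\PP^1$, the remaining characteristics were settled by Christ, He, and Tyomkin \cite[Theorem~A]{CHT25}, using tropical geometry and Severi varieties on $\PP^1\times\PP^1$. Theirs is the closest earlier result to ours.

Targets of higher genus present a new difficulty. Separable coverings depend on $2g-2-d(2h-2)$ parameters, while those that factor once through Frobenius depend on $2g-2-\frac dp(2h-2)$ parameters. The second number is the smaller one only if $h=0$. For other targets, a dimension count alone cannot show that a degeneration is separable.

\subsection{Main Results}

Our principal result is the following.

\begin{ThmA}
Let $Y$ be a smooth projective connected curve of genus $h$ over an algebraically closed field of any characteristic $p$, and let $d>1$. Then $H^\prim_{g,d}(Y)$ is non-empty and irreducible for all $g\ge 100d^5h$. If $p>d/2$, then the same holds for all $g\ge 40dh$.
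\end{ThmA}

The curve $Y$ need not be general or ordinary, and $d$ may be divisible by any power of $p$. For $h=0$ the hypothesis reads $g\ge 0$, and we recover \cite[Theorem~A]{CHT25}. The proof uses neither that theorem nor the results in characteristic zero. Under the same bounds, Corollary~\ref{cor:components} lists the components of the space of all simple coverings.

Theorem~A follows from two results on the stack of separable coverings of $Y$ by nodal curves. This stack is smooth, and we call two coverings \emph{equivalent} if they lie in the same component. The first result is linear in $d$ and $h$ in every characteristic.

\begin{ThmB}
Any two primitive nodal coverings of $Y$ of the same degree $d>1$ and the same arithmetic genus, each having at least $20dh$ nodes, are equivalent.
\end{ThmB}

The second result provides the nodes.

\begin{ThmC}
Let $h\ge 1$ and $d>1$. Assume that $g\ge 90d^5h$, or that $p>d/2$ and $g\ge 20dh$. Then every smooth connected covering of $Y$ of degree $d$ and genus $g$ is equivalent to a covering with at least one node.
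\end{ThmC}

For $h\ge1$, we do not reach the full range $g>d(h-1)+1$ of the theorem of Gabai and Kazez, and we do not expect the exponent $5$ to be optimal. This exponent comes only from Theorem~C. A bound linear in $dh$ there would give a linear bound in Theorem~A.

\subsection{The ideas of the proofs}

Theorems~B and~C start from the same degeneration. We map a covering to $Y\times\PP^1$ by an auxiliary rational function, and make its image pass close to about $g$ vertically stretched points over a valued field. This is the floor decomposition of Brugall\'e and Mikhalkin \cite{BM08}, which is also used in \cite{CHT25}; see \cite{Blo21} for a version over an elliptic curve. The reduction has nearly $g$ nodes, but its components may be inseparable over $Y$.

To prove Theorem~B, we remove the inseparability at the cost of $4dh$ nodes. We place these nodes so that they coalesce into cusps on the inseparable components. A deformation that remains inseparable must keep a definite part of the $\delta$-invariant of such a cusp, and this outweighs the excess dimension described above. A dimension count in the style of Harris and Caporaso--Harris \cite{Har86,CH98} then gives a reducible separable nodal covering, from which we recover the nodes we spent. Iterating, we arrive at $d$ copies of $Y$.

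For Theorem~C there are no nodes to spend. Instead, we measure inseparability by the valuation $w$ of the discriminant. By formal patching, as in \cite{HS99}, a node of the reduction with thickness greater than $2w$ can be turned into a node of the generic fiber. If this never happens along a boundary divisor, then the product of all the smoothing parameters divides a small power of the discriminant. Our floor decomposition has too many thick nodes for that.

\subsection{Reading guide}

Section~\ref{sec:prelim} collects basic facts on coverings and their models. The floor decomposition is constructed in Section~\ref{sec:floors}. Sections~\ref{sec:splitting} and~\ref{sec:nodes} prove Theorems~B and~C, and are independent of each other. Theorem~A is deduced in Section~\ref{sec:hurwitz}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

A \emph{covering} is a finite flat map $f\colon X\to Y$ from a reduced, possibly disconnected, curve. Coverings may be defined over extensions of $k$, and their properties are always meant geometrically. The genus is $g=1-\chi(\CO_X)$. We call $f$ \emph{nodal} (resp.\ \emph{smooth}) if it is separable on every component and $X$ is at worst nodal (resp.\ smooth). We set
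\[b:=2g-2-d(2h-2).\]

The letter $R$ denotes a complete discrete valuation ring containing $k$, with algebraically closed residue field, uniformizer $\pi$, fraction field $K$, and valuation $\nu$. We pass to finite extensions of $K$ without changing notation.

\subsection{Nodal coverings}

Let $\CH_{g,d}$ be the algebraic stack of nodal coverings of $Y$ of degree $d$ and genus $g$.

\begin{lem}\label{lem:smooth}
The stack $\CH_{g,d}$ is smooth and Deligne--Mumford, of pure dimension $b$. The general point of every component is a simple covering.
\end{lem}

\begin{proof}
The cotangent complex $L_f$ is perfect of amplitude $[-1,0]$ and generically zero. Its dual is therefore a sheaf $T^1_f$ of finite length placed in degree one, and the length is $(3g-3)+\chi(f^*T_Y)=b$. Hence $\Ext^i(L_f,\CM)=0$ for all $i\ne1$ and all line bundles $\CM$. Taking $\CM=\CO_X$ gives the first assertion. Since $T^1_f$ surjects onto $T^1_X$, the nodes can be smoothed.

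Fix $y\in Y(k)$ with local parameter $t$. Taking $\CM=\CO_X(-2f^*y)$, we see that restriction to $2y$ is a smooth morphism from $\CH_{g,d}$ to the stack of finite flat schemes over $k[t]/(t^2)$. The restrictions of smooth coverings lie in the smooth chart of monic polynomials $Q_0(T)+tQ_1(T)$ of degree $d$. Simplicity fails over $y$ only if $Q_0$ has at most $d-2$ distinct roots, or if $p=2$, $Q_0=(T-\zeta)^2Q$, and $(QQ_1)'(\zeta)=0$. These conditions have codimension at least two. As $y$ moves in a curve, the second assertion follows.
\end{proof}

In particular, connected components of $\CH_{g,d}$ are irreducible. We write $f\sim f'$ if $f$ and $f'$ are equivalent.

\begin{defn}
An \emph{$m$-gluing} of a nodal covering $f$ is a covering obtained by identifying $m$ disjoint pairs of smooth points of $X$, each pair lying in a fiber of $f$.
\end{defn}

\begin{lem}\label{lem:gluing}
Let $f$ be a nodal covering of degree $d>1$.
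\begin{enumerate}
\item If $f\sim f'$, then every $m$-gluing of $f$ is equivalent to an $m$-gluing of $f'$.
\item If $f$ is connected, then whether it factors through a given \'etale covering $Y'\to Y$ depends only on its equivalence class. In particular, so does primitivity.
\item If $f$ is primitive, then all its $m$-gluings are equivalent.
\item If $f$ is primitive, then it has a set of at most $d-1$ nodes such that its normalization at all the other nodes is primitive.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By sliding the pairs along the curve $X\times_YX$, we may assume that they lie in distinct \'etale fibers. Let $Z$ be the component of $f$. The choices of a covering in $Z$ and $m$ distinct \'etale fibers form an open, hence irreducible, substack of $Z\times Y^m$ that surjects onto $Z$. The choices of a pair in each of these fibers form a finite \'etale cover of it. Every component of this cover surjects onto $Z$.

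(2) The map $f$ factors through $Y'$ if and only if $X\times_YY'$ has a connected component of degree one over $X$. The number and the degrees of the connected components are locally constant in proper flat families of reduced curves.

(3) By (1), (2), and Lemma~\ref{lem:smooth}, we may assume that $f$ is simple. Its inertia groups act on the sheets by transpositions. The orbits of the normal subgroup they generate define an intermediate \'etale covering, so this subgroup is transitive, and hence equals $S_d$. Thus, the complement of the diagonal in $X\times_YX$ is irreducible, and so is the family of $m$-gluings.

(4) Every partial normalization $X'$ of $X$ has a largest \'etale $\CO_Y$-subalgebra of $\CO_{X'}$, of rank at most $d$. If the rank exceeds one, this subalgebra separates the two branches at some normalized node, since $f$ is primitive. Restoring that node lowers the rank. Start with the full normalization and repeat.
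\end{proof}

By (3) and (4), all but at most $d-1$ nodes of a primitive covering can be moved to arbitrary positions on its normalization without changing the equivalence class.

\subsection{Rational functions and their equations}

Let $f$ be an irreducible nodal covering, and $z\colon X\to\PP^1$ a map of degree $c>g$. The image cycle of $X$ in $Y\times\PP^1$ has an \emph{equation}
\[P=a_0+a_1T+\dots+a_dT^d,\qquad a_j\in H^0(Y,\CL),\quad\deg\CL=c,\]
obtained from the norm of $T-z$ by clearing denominators. The divisors of $a_0$ and $a_d$ are the push-forwards of the zeros and the poles of $z$. Let $\CP_c$ be the projective variety of tuples $(\CL,a_0,\dots,a_d)$ up to scalar.

The pairs $(f,z)$ that map $X$ birationally onto its image form a Deligne--Mumford stack $\CV_c$, and the equation defines a quasi-finite morphism $\CV_c\to\CP_c$. Since $H^1(X,z^*T_{\PP^1})=0$, the stack $\CV_c$ is smooth over $\CH_{g,d}$, and
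\begin{equation}\label{eq:dimV}
\dim\CV_c=b+2c+1-g=2c+g-1-d(2h-2).
\end{equation}

\subsection{Models and floors}\label{subsec:models}

Let $f\colon X\to Y_K$ be a smooth connected covering. The stack of stable maps to $Y$ is a proper algebraic stack in every characteristic \cite{AO01}, so we may assume that $f$ extends to a stable map over $R$. Its Stein factorization $\CX\to Y_R$ is the normalization of $Y_R$ in $X$. We call it the \emph{model} of $f$. It is finite and flat, and its special fiber $X_0$ is reduced and connected.

The \emph{floors} of $\CX$ are the normalizations $F$ of the irreducible components of $X_0$. We denote by $g_F$ the genus of $F$, and by $d_F$ and $q_F$ its degree and inseparable degree over $Y$. The total $\delta$-invariant of $X_0$ is
\begin{equation}\label{eq:delta}
\delta(X_0)=g-1-\sum_F(g_F-1)\le g-1+d.
\end{equation}

Every line bundle on $Y_K$ extends to $Y_R$. For a non-zero section $a$ over $Y_K$, let $\nu(a)$ be its valuation at the generic point of the special fiber, and $\bar a$ the reduction of a scalar multiple of $a$ of valuation zero. We write $w(\CX)$ for the valuation of the discriminant of $\CX\to Y_R$. It vanishes if and only if all floors are separable.

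Let $z$ be a non-constant rational function on $X$ with equation $P$. The \emph{height} of a floor is the valuation of $z$ along it. Over the completion of $K(Y)$, the polynomial $P/a_d$ is a product of characteristic polynomials of $z$, one for each floor. Hence the valuations of the roots of $P$ are the heights, counted with multiplicities $d_F$.

At a node $x$ of $X_0$ we have $\widehat\CO_{\CX,x}\cong R[[u,v]]/(uv-s)$. We call $s$ the \emph{parameter} of $x$. Suppose that no zero or pole of $z$ specializes to $x$. Then, up to a unit and a scalar, $z=u^m$ for some integer $m$. The heights of the two branches differ by $|m|\nu(s)$, and on the annulus of points specializing to $x$, the function $z$ takes $|m|$ times every value whose valuation lies strictly between these heights.

\begin{lem}\label{lem:newton}
Let $\alpha\in\overline K^\times$, and assume that $\nu(\alpha)$ is not a height.
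\begin{enumerate}
\item The minimum of $\nu(a_j\alpha^j)$ is attained at a single index $j$. The zeros of $\bar a_j$ are the specializations of the points $f(x)$ with $z(x)=\alpha$.
\item Over every zero of $\bar a_j$ that is not a zero of $\bar a_0\bar a_d$, a floor higher than $\nu(\alpha)$ meets a floor lower than $\nu(\alpha)$ in $X_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The uniqueness of $j$ is read off the Newton polygon. Thus, $\bar a_j$ is the reduction of $P(\alpha)$, whose divisor is the push-forward of $z^{-1}(\alpha)$. For (2), let $x_0\in X_0$ be a point over the given zero to which a point with $z=\alpha$ specializes. No zero or pole of $z$ specializes to $x_0$. If all floors through $x_0$ were higher than $\nu(\alpha)$, then $z/\alpha$ would be regular at $x_0$ by normality, and would vanish there. This is impossible, since it takes the value $1$. If all of them were lower, the same would apply to $\alpha/z$.
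\end{proof}

\section{Floor decomposed coverings}\label{sec:floors}

In this section, we find in each equivalence class a covering whose reduction has many nodes, and we bound its discriminant.

\begin{prop}\label{prop:floors}
Let $d>1$ and $g\ge 2dh$. Every smooth connected covering of degree $d$ and genus $g$ is equivalent to a smooth covering over a finite extension $K$ of $k(\!(\varpi)\!)$, where $\nu(\varpi)=1$, whose model $\CX$ has the following properties.
\begin{enumerate}
\item There are at least two floors.
\item There are $N\ge g-4dh-3d$ nodes $x_1,\dots,x_N$ of $X_0$. Each of them joins two different floors and is the only singular point in its fiber over $Y$.
\item We have $w(\CX)\le 2d^2(g+1)$, and the parameters $s_i$ of the nodes $x_i$ satisfy
\[\sum_{i=1}^N\nu(s_i)\ge\frac{(N-d)^3}{2d^2(g+1)}.\]
\end{enumerate}
\end{prop}

\begin{proof}
Set $c:=2g+1$, $n:=g-2dh$, and $M:=dn+1$.

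Step 1: \emph{The choice of the covering.} Line bundles of degree $c$ are very ample, so $\CV_c$ has a point over every smooth covering in the given class. Fixing the divisors of $a_0$ and $a_d$ imposes at most $2c$ conditions. After rescaling $z$, which costs one more dimension, we can fix the sections $a_0$ and $a_d$ themselves. By \eqref{eq:dimV}, we obtain a line bundle $\CL$ and an irreducible locally closed subset $V\subset H^0(Y,\CL)^{d+1}$ of dimension
\[\dim V\ge g-2-d(2h-2)\ge n+2,\]
on which $a_0$ and $a_d$ are constant. Its points are equations of birational pairs $(f,z)$, with $f$ smooth and in the given class.

Pick $P_0\in V(k)$, and distinct points $y_0,\dots,y_n\in Y(k)$ at which $a_0a_d\disc(P_0)$ does not vanish. On the closure of $V_K$ in the affine space, impose the $n+1$ conditions
\begin{equation}\label{eq:conditions}
\disc(P)(y_0)=\disc(P_0)(y_0),\qquad P(y_i,\varpi^i)=P_0(y_i,\varpi^i)\quad(1\le i\le n).
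\end{equation}
The solution set contains a closed irreducible curve $B$ through $P_0$. All but finitely many points of $B$ belong to $V_K$.

Consider the closure of $\varpi^MB$ in the affine space over $R$. Its special fiber contains the origin, and hence has dimension one. By flatness, every closed point of this fiber lifts to a $\overline K$-point. Thus, there is a solution $P\in V(\overline K)$ of \eqref{eq:conditions} with $\min_j\nu(a_j)=-M$. Let $(f,z)$ be the corresponding pair and $\CX$ its model. Since $\nu(a_0)=\nu(a_d)=0$, the Newton polygon of $P$ has at least two slopes. This proves (1).

Step 2: \emph{The nodes.} At least $n-d$ of the integers $1\le i\le n$ are not heights. For such an $i$, let $j$ be the index given by Lemma~\ref{lem:newton} for $\alpha=\varpi^i$. The section $P(\varpi^i)$ has valuation at most $-M+dn<0$, whereas its value at $y_i$ is integral by \eqref{eq:conditions}. Hence $\bar a_j(y_i)=0$, and over $y_i$ a floor higher than $i$ meets a floor lower than $i$.

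Let $I$ be the set of those indices for which, in addition, the $\delta$-invariants of the points over $y_i$ add up to one. Set $N:=|I|$. For $i\in I$, the only singular point over $y_i$ is a node. By \eqref{eq:delta}, we have $N+2(n-d-N)\le g-1+d$, which proves (2).

Step 3: \emph{The estimates.} The binary form $\varpi^MP$ is primitive over the local ring of $Y_R$ at the generic point of the special fiber. It defines an order in the integral closure of this ring in $K(X)$. The first condition in \eqref{eq:conditions} gives $\nu(\disc P)\le0$, so
\[w(\CX)\le\nu\big(\disc(\varpi^MP)\big)\le(2d-2)M\le 2d^2(g+1).\]

Every $i\in I$ lies in one of the at most $d-1$ open intervals between consecutive heights. Let $J$ be such an interval, containing $n_J\ge1$ elements of $I$. Its length is at least $n_J-1$. For $i\in I\cap J$, let $m_i>0$ be the integer $|m|$ attached in \S~\ref{subsec:models} to the node over $y_i$. Then $m_i\nu(s_i)\ge n_J-1$. Counting the preimages under $z$ of one value with valuation in $J$, we get $\sum_{i\in I\cap J}m_i\le c$. By the Cauchy--Schwarz inequality,
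\[\sum_{i\in I\cap J}\nu(s_i)\ge(n_J-1)\frac{n_J^2}{c}\ge\frac{(n_J-1)^3}{2(g+1)}.\]
Summing over $J$ and applying the power mean inequality proves (3).
\end{proof}

\section{A splitting result}\label{sec:splitting}

The main step in the proof of Theorem~B is the following theorem. It breaks a covering into pieces with the help of a few nodes, and returns these nodes afterwards.

\begin{thm}\label{thm:splitting}
Let $f$ be a smooth connected covering of degree $d>1$ and genus $g\ge 15dh$. Then, for some $m\le 4dh$, an $m$-gluing of $f$ is equivalent to a reducible nodal covering with at least $m$ nodes.
\end{thm}

\subsection{Two technical lemmas}\label{subsec:twoheights}

Let $\CX$ be a model, and $z$ a function of degree $c$ with exactly two heights, $0$ and $\nu(\tau)>0$, where $\tau\in R$. We speak of \emph{lower} and \emph{upper} floors accordingly, and denote by $e$ the total degree of the upper ones. Let $z_F$ be the restriction of $z$ to a lower floor $F$, or of $z/\tau$ to an upper one. Write
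\begin{equation}\label{eq:u}
a_j=\tau^{e-j}u_j\quad(j\le e),\qquad a_j=u_j\quad(j\ge e).
\end{equation}
By the shape of the Newton polygon, we can scale $P$ so that all $u_j$ are integral and $u_0,u_e,u_d$ have valuation zero. Let $\bar u\in\CP_c$ be the reduction of $(u_j)$.

The reductions of $\sum_{j\le e}u_jT^j$ and $\sum_{j\ge e}u_jT^{j-e}$ define curves $C^+$ and $C^-$ in $Y\times\PP^1$, which together determine $\bar u$. Their vertical components lie over zeros of $\bar a_e$. Their horizontal parts are the image cycles of the upper and the lower floors, respectively, under the maps $(f,z_F)$.

A \emph{junction} is a zero of $\bar a_e$ that is not a zero of $\bar a_0\bar a_d$. By Lemma~\ref{lem:newton} with $\alpha=\sqrt\tau$, an upper floor meets a lower floor over every junction. A \emph{free zero} is a zero of $\bar a_0\bar a_d$ that is a simple zero of $\bar a_0\bar a_e\bar a_d$. Over a free zero there is exactly one point that is either a zero of $z_F$ on an upper floor or a pole of $z_F$ on a lower floor. We say that the free zero \emph{belongs} to this floor.

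\begin{lem}\label{lem:count}
Let $\sigma$ be the number of junctions, and assume that at least $2g$ free zeros belong to each floor. Then the field of definition of $\bar u$ has transcendence degree over $k$ at most
\[2c+\sigma+\sum_F\Big(g_F-1-(2h-2)\frac{d_F}{q_F}\Big).\]
\end{lem}

\begin{proof}
The map $F\to Y$ is a power of Frobenius followed by a smooth covering of genus $g_F$ and degree $d_F/q_F$. By Lemma~\ref{lem:smooth}, all floors are defined over an algebraically closed subfield of the residue field of transcendence degree at most $\sum_F(2g_F-2-(2h-2)d_F/q_F)$.

Let $n_F$ be the number of free zeros belonging to $F$. The section $\bar a_0\bar a_e\bar a_d$ has at most $2c-\sum n_F+\sigma$ distinct zeros that are not free. Adjoin their coordinates, and pass to the algebraic closure. On an upper floor, the divisor of $z_F$ consists of $n_F$ points over free zeros and a divisor $-D_F$ supported over the zeros just adjoined. Thus, $z_F$ lies in the space $H^0(F,\CO(D_F))$, which is defined over our subfield and has dimension $n_F+1-g_F$. On a lower floor, the same holds for $1/z_F$. After we adjoin the coordinates of these functions, the curves $C^\pm$ are defined over our subfield. Adding the three contributions gives the bound.
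\end{proof}

The second lemma is a form of the classical fact that inseparable curves are very singular.

\begin{lem}\label{lem:insep}
Let $C\subset Y\times\AAA^1$ be an integral curve that dominates $Y$ inseparably. Let $x\in C$ be a closed point, $t$ an \'etale coordinate on $Y$ near its image, and $P$ a local equation of $C$. Then
\[\delta(C,x)\ge\tfrac14\dim\CO_{C,x}/(\partial P/\partial t).\]
\end{lem}

\begin{proof}
Denote the dimension on the right by $\mu$. The dualizing sheaf of $C$ is generated by $dT/(\partial P/\partial t)$. Hence $2\delta(C,x)=\mu-\rho$, where $\rho$ is the sum of the orders of $dT$ on the branches at $x$.

By inseparability, we may take $P$ to be a polynomial in $T_1:=T^p$. It then also defines a curve $C_1$, whose function field is the field of $p$-th powers in that of $C$. The analogues of $\mu$ and $\rho$ for $C_1$ and $dT_1$ are therefore $\mu/p$ and $\rho$. The $\delta$-invariant of $C_1$ is non-negative, so $\rho\le\mu/p\le\mu/2$.
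\end{proof}

\subsection{Proof of Theorem~\ref{thm:splitting}}

By Lemma~\ref{lem:gluing}~(1), we may assume that $f$ has a model $\CX$ as in Proposition~\ref{prop:floors}. If $h\ge1$, then $N\ge g-7dh\ge 8dh$. Thus, for every $h$, we can divide the floors into two non-empty classes, upper and lower, so that at least $4dh$ of the nodes $x_i$ join different classes. Indeed, a random division separates half of these nodes on average.

Step 1: \emph{A function with two heights and many cusps.} Pick $\tau_0\in R$ whose valuation is positive and is an integer multiple of every $\nu(s_i)$. The part of the divisor of $\tau_0$ supported on the upper floors is Cartier along the fibers of $X_0\to Y$ containing the $x_i$. Let $z_0\in K(X)$ be a local equation for it at all points of these fibers and at all generic points of $X_0$. Choose a finite set $\Sigma\subset Y(k)$ containing the images of the singular points of $X_0$, the images of the specializations of the zeros and poles of $z_0$, and the branch points of the separable parts of the floors.

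Set $r:=3$ if $p=2$, and $r:=2$ otherwise. On every inseparable floor $F$, mark
\[\frac{8hd_F}{(r-1)q_F}\]
points, in such a way that all marked points have distinct images in $Y\setminus\Sigma$. At a marked point, there are formal coordinates in which $F\to Y$ is given by $t=x^{q_F}$.

Let $\CM$ be a sufficiently ample line bundle on $\CX$. We choose sections $\phi_1,\phi_2$ of $\CM$ such that $z:=z_0\phi_1/\phi_2$ has the following properties.
\begin{enumerate}
\item[(a)] At each marked point, $z_F=\zeta+x^r+\cdots$ for a constant $\zeta$. The values of the functions $z_F$ at the points of its fiber are distinct, finite, and non-zero.
\item[(b)] The horizontal parts of $C^\pm$ are reduced.
\item[(c)] The zeros of $\phi_1\phi_2$ on $X_0$ are simple, and lie in distinct fibers over $Y\setminus\Sigma$ that contain no marked points.
\item[(d)] Over the open subset of $Y_K$ above which $z_0$ and $\phi_2$ are invertible, $(f,z)$ maps $X$ birationally onto a nodal curve.
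\end{enumerate}
Condition (a) prescribes finitely many jets on $X_0$. So does (b), since it suffices to require distinct values and non-zero differentials on one more fiber. General sections on $X_0$ with these jets satisfy (c). Their lifts to $\CX$ are Zariski dense in $H^0(X,\CM)^2$, so it remains to check (d) for general sections over $K$. For these, the finitely many ramified fibers are embedded, and a triple point or a tangency over a given point of $Y$ imposes two conditions.

The heights of $z$ are $0$ and $\nu(\tau_0)$. Lemma~\ref{lem:newton}~(1), with $\alpha=\sqrt{\tau_0}$, now gives three facts. The image of every node $x_i$ joining the two classes is a junction. The images of the zeros of $\phi_1$ on upper floors and of $\phi_2$ on lower floors are free zeros. Finally, $\bar a_0\bar a_e\bar a_d$ does not vanish under the marked points. In particular, there are at least $4dh$ junctions, and we may assume that at least $2(g+4dh)$ free zeros belong to each floor.

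Let $f^\sharp\colon X^\sharp\to Y_K$ be obtained by gluing all pairs of points of $X$ that specialize to a marked point and have the same image under $(f,z)$. At one marked point, the number of pairs is the rank of the finite $R$-module $R[[x]]/R[[t]][z]$, with $z/\tau_0$ in place of $z$ on an upper floor. This is at most the number $(r-1)(q_F-1)/2$ of gaps of the semigroup $\langle r,q_F\rangle$. Hence $f^\sharp$ is an $m$-gluing with $m\le 4dh$. Set $g^\sharp:=g+m$.

Step 2: \emph{Passing to a boundary divisor.} Let $S$ be an irreducible variety, \'etale over the stack $\CV_c$ of pairs of genus $g^\sharp$, with a $K$-point $s$ over $(f^\sharp,z)$. Let $\tau$ be the coordinate on $\GG_m$. The formulas \eqref{eq:u} define a quasi-finite morphism
\[\big((u_j),\tau\big)\colon S\times\GG_m\to\CP_c\times\AAA^1.\]
By Zariski's Main Theorem, $S\times\GG_m$ is open and dense in a normal variety $\overline S$ that is finite over $\CP_c\times\AAA^1$. The point $(s,\tau_0)$ specializes to a closed point of $\overline S$. Let $\Lambda$ be the completed local ring there. It is a normal domain.

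Let $\mathfrak p\subset\Lambda$ be a minimal prime over $(\tau)$, and $R'$ a complete discrete valuation ring dominating $\Lambda_{\mathfrak p}$, with algebraically closed residue field $\kappa$. The generic pair over $S$ gives a smooth covering over the fraction field of $R'$, which is equivalent to $f^\sharp$. Let $\CX'$ be its model. The sections $u_0,u_e,u_d$ are non-zero modulo $\mathfrak p$, so we are again in the setting of \S~\ref{subsec:twoheights}. We use primes for the objects attached to $\CX'$. We will show that the reducible curve $X_0'$ is the desired covering.

A valuation ring of $\kappa$ dominating $\Lambda/\mathfrak p$ specializes $C'^\pm$ to $C^\pm$. By (b), the floors of $\CX'$ map birationally onto the distinct horizontal components of $C'^\pm$. Each floor $F$ of $\CX$ occurs in the specialization of exactly one floor $F'$ of $\CX'$. Junctions lift to junctions, and free zeros belonging to $F$ lift to free zeros belonging to $F'$. Thus, $\sigma'\ge 4dh$, and Lemma~\ref{lem:count} applies to $\CX'$.

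The prime $\mathfrak p$ lies over the generic point of a divisor in $\overline S$ that is finite over $\CP_c$. By \eqref{eq:dimV}, the point $\bar u'$ therefore has transcendence degree $2c+g^\sharp-1-d(2h-2)$. Lemma~\ref{lem:count} and \eqref{eq:delta} give
\begin{equation}\label{eq:upper}
\delta(X_0')\le\sigma'+(2h-2)\sum_{F'}d_{F'}\Big(1-\frac1{q_{F'}}\Big).
\end{equation}

Step 3: \emph{Near the cusps, $\CX'$ coincides with its image.} Fix a marked point on a floor $F$, which we assume to be lower. For an upper floor, use the coordinate $T/\tau$ instead of $T$. Let $\CC\subset Y\times\PP^1\times\Spec\Lambda$ be the curve $P=0$, and $U$ its local scheme at the image of the marked point. By (a), the closed fiber of $U$ is the reduced germ $(T-\zeta)^{q_F}=t^r+\cdots$. Hence the subscheme $\Gamma\subset U$ defined by $\partial P/\partial t$ is finite and flat over $\Lambda$, of degree $(r-1)q_F$. It contains the non-smooth locus of $U\to\Spec\Lambda$.

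We claim that the generic fiber of $U$ is smooth. Otherwise, an irreducible component of the non-smooth locus surjects onto $\Spec\Lambda$. Over the preimage of $S\times\GG_m$, the universal curve of $S$ maps to $\CC$, and the locus in $\CC$ over which this map is not an isomorphism is closed. This locus contains the generic point of our component, because the generic covering is smooth. So it contains a point of $U$ lying over $(s,\tau_0)$. But at such points $X^\sharp$ is isomorphic to its image, by (d) and the construction of $X^\sharp$. By Nakayama's lemma and flatness, the universal map is an isomorphism there, a contradiction.

It follows that $\CC_{R'}$ is normal at the points of $\Gamma_\kappa$. It is also quasi-finite over $Y_{R'}$ there. By Zariski's Main Theorem, it is isomorphic to $\CX'$ near these points.

Step 4: \emph{All floors of $\CX'$ are separable.} Let $F'$ be an inseparable floor. Its equation has zero derivative in $T$, and specializes to a product of distinct irreducible polynomials. Each factor then has zero derivative. Thus, all floors $F$ in the specialization of $F'$ are inseparable.

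The schemes $\Gamma_\kappa$ attached to the marked points of these floors are disjoint and have total length $\sum_F8hd_F=8hd_{F'}$. They lie on the image of $F'$ and on no other component, and they do not lie over junctions. By Step~3 and Lemma~\ref{lem:insep}, they contribute at least $2hd_{F'}$ to $\delta(X_0')$. Every junction contributes at least one, so
\begin{equation}\label{eq:lower}
\delta(X_0')\ge\sigma'+2h\sum_{q_{F'}>1}d_{F'}.
\end{equation}
We have $2h>(2h-2)(1-1/q)$ for all $h\ge0$ and $q>1$. Comparing \eqref{eq:upper} and \eqref{eq:lower}, we conclude that all floors are separable and that $\delta(X_0')=\sigma'$. Hence the only singularities of $X_0'$ are nodes, one over each junction. So $X_0'$ is a reducible nodal covering with $\sigma'\ge 4dh\ge m$ nodes. The family $\CX'$ shows that it is equivalent to $f^\sharp$. \qed

\subsection{Proof of Theorem~B}

Let $f$ be a primitive nodal covering of genus $g$ with at least $20dh$ nodes. Then $g\ge 20dh$, since for $h\ge1$ no component is rational. Among the equivalent coverings with at least $5dh$ nodes, choose one with the largest number of irreducible components. Let $X_j$ be the components of its normalization, with degrees $d_j$ and genera $g_j$. We claim that all $d_j$ equal $1$. Assume that this is not so.

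First, we arrange that $d_j>1$ and $g_j\ge 15d_jh$ for some $j$. If there is no such index, then $h\ge1$ and $g_i\le 15d_ih$ for all $i$. Pick $j$ with $d_j>1$, and set $l:=15d_jh-g_j$. The number of nodes is at least $g-\sum g_i\ge 5dh+l$. By Lemma~\ref{lem:gluing}, we can move $l$ of them so that both of their branches lie on $X_j$, and then smooth them. This preserves the number of components and leaves at least $5dh$ nodes.

Now apply Theorem~\ref{thm:splitting} to $X_j$. It requires $m\le 4dh$ nodes. If $h=0$, then $m=0$. Otherwise, $m\le 5dh-(d-1)$, so we can move $m$ nodes into the required positions on $X_j$. By Lemma~\ref{lem:gluing}~(1), we may then replace this $m$-gluing of $X_j$ with a reducible covering having at least $m$ nodes. The number of components grows and the number of nodes does not drop. This contradiction proves the claim.

Thus, $f$ is equivalent to a gluing of $d$ copies of $Y$. Such a gluing defines a connected graph on $d$ vertices with $g-1-d(h-1)\ge 5dh$ edges. Since the nodes can slide along $Y$, Lemma~\ref{lem:gluing}~(3) shows that its class is determined by $g$ and any one spanning tree.

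Suppose that the number of edges is at least $d$. Then two trees that differ in one edge are contained in a common graph, and hence give the same class. Any two trees on $d$ given vertices are joined by a sequence of such exchanges, so there is only one class. If the number of edges is $d-1$, then $h=g=0$. In this case, the smooth connected coverings are given by the separable rational functions of degree $d$, which form an irreducible variety. \qed

\section{Existence of nodal coverings}\label{sec:nodes}

In this section, we prove Theorem~C. We begin with a criterion for passing from a node of the reduction to a node of the covering itself.

\subsection{A patching lemma}

Let $\CX$ be the model of a smooth covering $f$, and $x\in X_0$ a node with parameter $s$. The ring $A:=\widehat\CO_{\CX,x}$ is finite and free over the completed local ring $R[[t]]$ of $Y_R$. Let $w_x$ be the least valuation of a coefficient of its discriminant. Then $w_x\le w(\CX)$, and $w_x=0$ if the floors through $x$ are separable.

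\begin{lem}\label{lem:patching}
If $\nu(s)>2w_x$, then $f$ is equivalent to a covering with a node.
\end{lem}

\begin{proof}
Normalize $\nu(\pi)=1$, and write $w:=w_x$. Let $\varphi\in R[[u,v]]$ represent the image of $t$ in $A=R[[u,v]]/(uv-s)$. Let $E$ be the $\pi$-adic completion of $R[\lambda]$, and consider the $E[[t]]$-algebra
\[A_\lambda:=E[[u,v]]/(uv-\lambda s),\qquad t\mapsto\varphi.\]
The sequence $\pi,t$ is regular on $A_\lambda$, with quotient $(A/(\pi,t))[\lambda]$. Hence $A_\lambda$ is finite and free over $E[[t]]$. Modulo $(\lambda-1)s$, it is the base change of $A$.

Step 1: \emph{The family is trivial on the boundary of the disc.} Let $\Omega$ be the $\pi$-adic completion of $E[[t]][t^{-1}]$, and let $D$ and $D'$ be the base changes of $A$ and $A_\lambda$ to $\Omega$. The discriminant of $D$ is $\pi^w$ times a unit. So a basis $(e_i)$ of $D$ has a trace-dual basis $(e_i^*)$ in $\pi^{-w}D$. It satisfies $\sum e_ie_i^*=1$ and $\sum\alpha e_i\otimes e_i^*=\sum e_i\otimes\alpha e_i^*$ for all $\alpha\in D$.

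Suppose that $\Phi\colon D\to D'$ is a linear isomorphism whose defect $\eta(\alpha,\beta):=\Phi(\alpha\beta)-\Phi(\alpha)\Phi(\beta)$ is divisible by an element $\theta\in\pi^{2w+1}\Omega$. Initially, we have such a map with $\theta=(\lambda-1)s$. Set $\Psi(\alpha):=\sum_i\Phi(e_i^*)\eta(e_i,\alpha)$, which is divisible by $\theta\pi^{-w}$. Multiply the identity
\[\eta(e_i\alpha,\beta)+\eta(e_i,\alpha)\Phi(\beta)=\eta(e_i,\alpha\beta)+\Phi(e_i)\eta(\alpha,\beta)\]
by $\Phi(e_i^*)$ and sum over $i$. This gives
\[\Phi(\alpha)\Psi(\beta)+\Psi(\alpha)\Phi(\beta)\equiv\Psi(\alpha\beta)+\eta(\alpha,\beta)\pmod{\theta^2\pi^{-w}}.\]
Hence the defect of $\Phi+\Psi$ is divisible by $\theta^2\pi^{-2w}$. The iteration converges to an isomorphism of algebras $D\to D'$, which is the identity at $\lambda=1$.

Step 2: \emph{Patching.} Modulo each power of $\pi$, take the constant family $\CX_E\to Y_E$, and replace the factor $A\otimes E[[t]]$ of its completion along $t=0$ with $A_\lambda$. By Step~1 and formal gluing \cite{BL95}, this defines a compatible system of finite flat coverings. By Grothendieck's existence theorem, it comes from a finite flat covering of $Y_E$.

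At $\lambda=1$, we recover $\CX$. At $\lambda=0$, the completed local rings at closed points are those of $\CX$, except that $A$ is replaced with $R[[u,v]]/(uv)$. The generic fiber at $\lambda=0$ is therefore separable, and its only singularity is a node. The fibers that are nodal coverings form an open subset of the irreducible scheme $\Spec E[1/\pi]$, so the two coverings are equivalent.
\end{proof}

\subsection{Proof of Theorem~C}

Let $Z\subset\CH_{g,d}$ be the component of the given covering, and assume that all coverings in $Z$ are smooth. Take a model $\CX$ as in Proposition~\ref{prop:floors}. Since $h\ge 1$, we have $N\ge g-7dh$.

Let $\tilde f_0$ be the special fiber of the associated stable map. No curve is contracted to a node $x_i$. Indeed, such a curve would have arithmetic genus zero and meet the rest of the fiber in two points, contrary to stability. Thus, the $x_i$ are nodes at which $\tilde f_0$ is quasi-finite.

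Choose a chart $(W,o)$ of the stack of stable maps at $\tilde f_0$, smooth of relative dimension $a$. Lift our $R$-point to it. The preimage of the closure of $Z$ has pure dimension $b+a$. Let $\Lambda$ be the normalization of a component of its completed local ring at $o$ through which the $R$-point factors. Then $\Lambda$ is a complete normal local domain of dimension $b+a$, its generic point maps to $Z$, and we may assume that we have a local homomorphism $\Lambda\to R$. At $x_i$, the universal curve over $\Lambda$ is given by $uv=\mathbf s_i$, where $\mathbf s_i\in\Lambda$ maps to $s_i$ up to a unit.

Step 1: \emph{A prime $\mathfrak p\subset\Lambda$ of height one contains at most $10dh$ of the $\mathbf s_i$.} Consider the locus in $W$ where all $N$ nodes persist, and normalize these nodes. The resulting nodal curves vary in a stack of dimension $3(g-1-N)$. The deformations of the map from a fixed curve have dimension at most $3d$. To see this, note that a section of the pullback of $T_Y$ is determined by its restrictions to the floors, and that $h^0(F,f^*T_Y)\le 2d_F+1\le 3d_F$. Finally, each of the $N$ pairs of points moves in at most one dimension, by quasi-finiteness. Hence
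\[\dim\Lambda/(\mathbf s_1,\dots,\mathbf s_N)\le a+3(g-1+d)-2N.\]
If $\mathfrak p$ contains $l$ of the $\mathbf s_i$, then the left-hand side is at least $(b+a-1)-(N-l)$. Therefore,
\[l\le 3(g-1+d)-N-b+1=g-N+2dh+d\le 10dh.\]

For every such $\mathfrak p$, choose a complete discrete valuation ring with algebraically closed residue field dominating $\Lambda_{\mathfrak p}$, and denote its valuation by $\nu_{\mathfrak p}$. The universal stable map gives a model $\CX_{\mathfrak p}$ of a covering in $Z$. If $\mathbf s_i\in\mathfrak p$, then this model has a node with parameter $\mathbf s_i$. By our assumption on $Z$ and Lemma~\ref{lem:patching},
\begin{equation}\label{eq:short}
\nu_{\mathfrak p}(\mathbf s_i)\le 2w(\CX_{\mathfrak p})\qquad\text{for all $i$ and $\mathfrak p$.}
\end{equation}

Step 2: \emph{The case $g\ge 90d^5h$.} Pick $y\in Y(k)$ over which $\tilde f_0$ is finite, and at which the value of the discriminant of $\CX$ has valuation exactly $w(\CX)$. All but finitely many points have these properties. The universal map is finite and flat near $\{y\}\times\Spec\Lambda$. Let $\epsilon\in\Lambda$ be the discriminant of its fiber over $y$. The image of $\epsilon$ in $R$ has valuation $w(\CX)$, and $w(\CX_{\mathfrak p})\le\nu_{\mathfrak p}(\epsilon)$ for all $\mathfrak p$.

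By Step~1 and \eqref{eq:short}, we have $\nu_{\mathfrak p}(\mathbf s_1\cdots\mathbf s_N)\le 20dh\,\nu_{\mathfrak p}(\epsilon)$ for every prime of height one. As $\Lambda$ is normal, $\mathbf s_1\cdots\mathbf s_N$ divides $\epsilon^{20dh}$. Mapping to $R$ and using Proposition~\ref{prop:floors}~(3), we obtain
\[(g-8dh)^3\le(N-d)^3\le 80d^5h\,(g+1)^2.\]
Since $g\ge 90d^5h$ and $d\ge2$, we have $8dh\le g/180$ and $g+1\le 1.001g$. The inequality then gives $g<82d^5h$, a contradiction.

Step 3: \emph{The case $p>d/2$ and $g\ge 20dh$.} The degree of an inseparable floor is divisible by $p$, so $\CX$ has at most one such floor $F$. By Lemma~\ref{lem:patching}, no $x_i$ joins two separable floors. Hence every $x_i$ joins $F$ to a separable floor.

Let $\mathfrak p$ be a prime of height one containing $\mathbf s_1$. Since $N\ge 13dh$, Step~1 shows that some $x_i$ is smoothed over $\mathfrak p$. The floor of $\CX_{\mathfrak p}$ that specializes onto $F$ then also specializes onto a separable floor. Thus, every floor of $\CX_{\mathfrak p}$ meets the open locus where the universal map is \'etale, and $w(\CX_{\mathfrak p})=0$. This contradicts \eqref{eq:short} for $i=1$. \qed

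\section{Irreducibility of Hurwitz spaces}\label{sec:hurwitz}

It remains to combine Theorems~B and~C.

\begin{proof}[Proof of Theorem~A]
Since $g\ge dh$, there is a connected gluing of $d$ copies of $Y$ of genus $g$. It has a section, and hence is primitive. By Lemmas~\ref{lem:smooth} and~\ref{lem:gluing}~(2), the space $H^\prim_{g,d}(Y)$ is non-empty, and it is dense in the union of the components of $\CH_{g,d}$ that parametrize primitive coverings. We must show that there is only one such component. By Theorem~B, it suffices to find in each of them a covering with at least $20dh$ nodes. For $h=0$, there is nothing to prove.

Assume that $h\ge1$, and pick a covering in the component with the largest number of nodes. Let $X_j$ be the components of its normalization, with degrees $d_j$ and genera $g_j$. By maximality and Lemma~\ref{lem:gluing}~(1), no $X_j$ is equivalent to a covering with a node. Theorem~C gives $g_j<90d_j^5h$, and also $g_j<20d_jh$ if $p>d/2$. Both bounds are trivial when $d_j=1$. The number of nodes is at least $g-\sum g_j$. Under the first hypothesis, this is at least $10d^5h\ge 20dh$. Under the second, it is at least $40dh-20dh=20dh$.
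\end{proof}

\begin{cor}\label{cor:components}
Under either hypothesis of Theorem~A, the irreducible components of the space of connected simple coverings of $Y$ of degree $d$ and genus $g$ are in bijection with the isomorphism classes of connected \'etale coverings $Y'\to Y$ whose degree $e$ divides $d$ and satisfies $1\le e<d$.
\end{cor}

\begin{proof}
A connected simple covering is the composition of a primitive simple covering $X\to Y'$ and its maximal intermediate \'etale covering $Y'\to Y$. The degree $e$ of the latter is less than $d$, because $b>0$. By Lemma~\ref{lem:gluing}~(2), the isomorphism class of $Y'\to Y$ is constant on components. The locus with a given $Y'$ is the image of $H^\prim_{g,d/e}(Y')$. Since $Y'$ has genus at most $eh$, Theorem~A shows that this locus is non-empty and irreducible.
\end{proof}

\begin{thebibliography}{GHS02}

\bibitem[AO01]{AO01} D.~Abramovich and F.~Oort, \emph{Stable maps and Hurwitz schemes in mixed characteristics}, Contemp. Math. \textbf{276} (2001), 89--100.

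\bibitem[BE84]{BE84} I.~Berstein and A.~L. Edmonds, \emph{On the classification of generic branched coverings of surfaces}, Illinois J. Math. \textbf{28} (1984), 64--82.

\bibitem[BL95]{BL95} A.~Beauville and Y.~Laszlo, \emph{Un lemme de descente}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{320} (1995), 335--340.

\bibitem[Blo21]{Blo21} T.~Blomme, \emph{Floor diagrams and enumerative invariants of line bundles over an elliptic curve}, arXiv:2112.05439.

\bibitem[BM08]{BM08} E.~Brugall\'e and G.~Mikhalkin, \emph{Floor decompositions of tropical curves: the planar case}, Proceedings of G\"okova Geometry-Topology Conference 2008, 64--90.

\bibitem[Buj14]{Buj14} G.~Bujokas, \emph{The Hurwitz space of covers of an elliptic curve $E$ and the Severi variety of curves in $E\times\PP^1$}, arXiv:1409.0927.

\bibitem[CH98]{CH98} L.~Caporaso and J.~Harris, \emph{Counting plane curves of any genus}, Invent. Math. \textbf{131} (1998), 345--392.

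\bibitem[CHT25]{CHT25} K.~Christ, X.~He, and I.~Tyomkin, \emph{The irreducibility of Hurwitz spaces and Severi varieties on toric surfaces}, arXiv:2501.16238.

\bibitem[Ful69]{Ful69} W.~Fulton, \emph{Hurwitz schemes and irreducibility of moduli of algebraic curves}, Ann. of Math. (2) \textbf{90} (1969), 542--575.

\bibitem[GHS02]{GHS02} T.~Graber, J.~Harris, and J.~Starr, \emph{A note on Hurwitz schemes of covers of a positive genus curve}, arXiv:math/0205056.

\bibitem[GK87]{GK87} D.~Gabai and W.~H. Kazez, \emph{The classification of maps of surfaces}, Invent. Math. \textbf{90} (1987), 219--242.

\bibitem[Har86]{Har86} J.~Harris, \emph{On the Severi problem}, Invent. Math. \textbf{84} (1986), 445--461.

\bibitem[HS99]{HS99} D.~Harbater and K.~F. Stevenson, \emph{Patching and thickening problems}, J. Algebra \textbf{212} (1999), 272--304.

\bibitem[Kan05]{Kan05} V.~Kanev, \emph{Irreducibility of Hurwitz spaces}, arXiv:math/0509154.

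\bibitem[Oss08]{Oss08} B.~Osserman, \emph{Linear series and the existence of branched covers}, Compos. Math. \textbf{144} (2008), 89--106.

\end{thebibliography}
\end{document}
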